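\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\mm}{\mathbf m}
\newcommand{\jj}{\mathbf j}
\newcommand{\ff}{\mathbf f}
\newcommand{\bK}{\mathbf K}
\newcommand{\bB}{\mathbf B}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
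\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[A.S. global well-posedness for the periodic 3D quintic NLS]{Almost sure global well-posedness for the periodic 3D defocusing quintic nonlinear Schr\"odinger equation above $H^{3/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing quintic nonlinear Schr\"odinger equation on $\T^3$ is almost surely globally well-posed for Gaussian data of any regularity above $\frac34$. In particular, the defocusing solutions that Nahmod and Staffilani constructed above regularity $\frac{11}{12}$ exist for all time.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the long time behavior of the energy-critical nonlinear Schr\"odinger equation (NLS) on $\T^3$ when the datum is random and has infinite energy. In $H^1(\T^3)$ global solutions were obtained by Herr, Tataru and Tzvetkov \cite{HTT} for small data, and by Ionescu and Pausader \cite{IP} for large data in the defocusing case, building on \cite{CKSTT}. Below $H^1$ the problem is supercritical. Following Bourgain \cite{B}, Nahmod and Staffilani \cite{NS} constructed local solutions for Gaussian data of regularity just below $1-\alpha$, where $0<\alpha<\frac1{12}$. After a gauge transformation these solutions differ from the linear evolution by a function in $H^s$, $1+4\alpha<s<\frac32-2\alpha$. They raised the question of continuing them globally. The published version of \cite{NS} reaches any prescribed time, but only with positive probability.

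The local theory has since gone much further. Deng, Nahmod and Yue \cite{DNY} cover, after Wick ordering, the whole probabilistically subcritical range $\alpha<\frac54$. Yue \cite{Y} and Luo \cite{Luo} extend \cite{NS} to other dimensions and powers. None of these works gives global solutions for the data of \cite{NS}. In the absence of an invariant measure, the usual route is to bound the energy of the nonlinear part of the solution, as in Burq and Tzvetkov \cite{BT}, and then to perturb the deterministic theory, as in B\'enyi, Oh and Pocovnicu \cite{BOP}. See \cite{OP} for the periodic wave equation and \cite{OOP} for NLS on $\R^5$ and $\R^6$.

We follow this route, and the main difficulty is the energy bound. Write the solution as $z+v$, with $z$ the linear evolution. The energy of $v$ changes by $-\re\langle\nabla v,\nabla z\rangle$, and $\nabla z\notin L^2$. Since $v$ depends on $z$, we have to show that the two are only weakly correlated. We must also do so with a bound that is linear in the energy, which rules out the space-time bounds of \cite{IP}.

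Our argument is by counting. While the energy is at most $E$, we show that about $EM^{5/2}$ bits describe the equation satisfied at frequency $M$, up to an error $EM^{-5/4}$ in $L^1_{t,x}$. So few bits cannot reveal much of the Gaussian coefficients. The description uses an $L^{20/3}_{t,x}$ bound, which comes from a Morawetz estimate with a Monge--Amp\`ere weight. Such weights go back to Serre's compensated integrability \cite{Se}, and the computation that gives the dispersive term a sign is of the type in Kolesnikov \cite{Ko}. The division of space-time into good and bad cells is in the spirit of \cite{CKN}. The use of the unitary propagator of a low frequency potential is borrowed from the method of random averaging operators, see \cite{DNYH}.

\medskip
We study the initial value problem
\begin{equation}\label{IVP}
iu_t+\Delta u=|u|^4u,\qquad u(0)=\phi^\omega,\qquad x\in\T^3=(\R/2\pi\Z)^3.
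\end{equation}
Integrals over $\T^3$ are normalized so that $\int 1=1$.

\begin{definition}
Let $(g_n)_{n\in\Z^3}$ be independent standard complex Gaussians. Given coefficients with
\begin{equation}\label{coef}
|b_n|\le C_0\langle n\rangle^{-\frac52+\alpha},
\end{equation}
we set $\phi^\omega=\sum_n b_ng_n(\omega)e^{in\cdot x}$.
\end{definition}

The data of \cite{NS} have $b_n=\langle n\rangle^{-5/2+\alpha}$. Almost surely they lie in $H^\sigma$ exactly when $\sigma<1-\alpha$.

\begin{theorem}[Main Theorem]\label{main}
Let $0<\alpha<\frac14$ and assume \eqref{coef}. Almost surely, \eqref{IVP} has a solution $u$ on $\R\times\T^3$ such that
\[
\exp\Big(3i\int_0^t\!\!\int|u|^4\Big)u(t)-e^{it\Delta}\phi^\omega\in X^s(I)\cap C(I;H^s(\T^3))
\]
for every bounded interval $I\ni0$ and every $1\le s<\frac32-\alpha$. On each such $I$ it is the only solution that has this property with $s=1$.
\end{theorem}

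The space $X^s$ is the one used in \cite{HTT,NS}; it is recalled in Section \ref{spaces}.

\begin{remark}
For the defocusing sign, Theorem \ref{main} covers all the pairs $(\alpha,s)$ of \cite{NS} and triples the range of $\alpha$. The nonlinear part gains almost half a derivative, so one may expect the same statement for all $\alpha<\frac12$. We do not prove this. The exponent $\frac14$ is where the count of bad cells in Proposition \ref{high} ceases to suffice.
\end{remark}

\section{The gauged equation and its energy}

Put $\LL=i\partial_t+\Delta$ and
\[
F(u)=|u|^4u,\qquad \gamma(t)=3\int|u|^4,\qquad \NN(u)=F(u)-\gamma u.
\]
As in \cite{NS}, multiplication by $\exp(i\int_0^t\gamma)$ turns \eqref{IVP} into
\begin{equation}\label{gauged}
\LL u=\NN(u),\qquad u(0)=\phi^\omega .
\end{equation}
From now on $u$ solves \eqref{gauged}, and
\[
z=e^{it\Delta}\phi^\omega,\qquad v=u-z,\qquad \kappa=\tfrac14-\alpha .
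\]
The gauge is invertible, and negative times are reached by complex conjugation. Hence Theorem \ref{main} follows from the next statement.

\begin{theorem}\label{main2}
Let $T\ge1$. Almost surely, \eqref{gauged} has a solution with $v\in X^s([0,T])\cap C([0,T];H^s)$ for all $1\le s<\frac32-\alpha$. Solutions with $v\in X^1\cap C_tH^1$ are unique on every interval $[0,\tau]$.
\end{theorem}

Let $P_{\le N}$ have a smooth radial symbol, equal to $1$ for $|n|\le N$ and to $0$ for $|n|\ge2N$. For dyadic $N$ put $P_N=P_{\le N}-P_{\le N/2}$, with $P_1=P_{\le1}$, and $\tilde P_N=P_{\le2N}-P_{\le N/4}$. We abbreviate $f_N=P_Nf$, and similarly $f_{\le N}$ and $f_{>N}$.

If $(b_n)$ is finitely supported, then $u$ is smooth and global, by \cite{IP} and persistence of regularity. The mass and energy of $u$ are conserved, and so is $\|\nabla z\|_2$. Therefore
\begin{equation}\label{energy}
\EE(t):=\tfrac12\|\nabla v\|_2^2+\tfrac16\|u\|_6^6=\EE(0)-\sum_M\Gamma_M(t),\qquad \Gamma_M:=\re\langle\nabla v_M,\nabla z\rangle .
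\end{equation}

\section{Probabilistic Tools}

Let $Z$ be a centered Gaussian field on $[0,T]\times\T^3$ with $\E|Z(t,x)|^2\le a^2$ and $\E\|\nabla_{t,x}Z\|_\infty\le M^Ca$. A union bound on a fine grid gives
\begin{equation}\label{sup}
\E\|Z\|_\infty\lesssim a\sqrt{\log 2M}.
\end{equation}
Since $z$ is periodic in time, it follows that the event
\[
\Omega_R=\big\{\|z_N\|_{L^\infty(\R\times\T^3)}\le RN^{-\frac34-\frac\kappa2}\text{ for all }N\big\}
\]
satisfies $\pr(\Omega_R^c)\lesssim1/R$, uniformly under \eqref{coef}.

In the next two lemmata $g$ is a standard Gaussian vector in $\C^n$, and $\BB$ is a set with $\pr(\BB)\ge e^{-k}$, $k\ge1$. The first uses the volume argument of Pajor and Talagrand for the dual Sudakov inequality, see \cite{LT}.

\begin{lemma}\label{refine}
Let $\CC$ be closed, convex and symmetric, with $\pr(\CC)\ge\frac12$. There is $\BB'\subset\BB$ with $\pr(\BB')\ge e^{-Ck}$ and $\BB'-\BB'\subset6\CC$.
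\end{lemma}
\begin{proof}
Let $D$ be the Euclidean ball of radius $\sqrt{k+1}$. The Gaussian isoperimetric inequality \cite{LT} gives $\pr(g\notin\CC+D)\le e^{-k-1}$, so at least half of $\BB$ lies in $\CC+D$. Take a maximal family of disjoint sets $h_i+\CC$ with $h_i\in D$. By symmetry $\pr(h+\CC)\ge e^{-|h|^2}\pr(\CC)$, so the family has at most $2e^{k+1}$ members. By maximality the sets $h_i+3\CC$ cover $\CC+D$. Intersect $\BB$ with the best of them.
\end{proof}

\begin{lemma}\label{cond}
Let $g,g'$ be independent and conditioned on $\BB$, and write $\E_\BB$ for the corresponding expectation. Then $|\E_\BB\, g|\le\sqrt k$. If $A$ is Hermitian and $\|A\|\le1$, then
\[
|\E_\BB\langle A(g-g'),g-g'\rangle|\lesssim|\tr A|+\|A\|_{HS}^2+k .
\]
\end{lemma}
\begin{proof}
By Jensen's inequality, $\E_\BB f\le k+\log\E e^f$. The choice $f=2\re\langle g,h\rangle$ with $h=\E_\BB\,g$ gives the first claim. For the second, argue in the same way on $\BB\times\BB$ with $f=\pm\frac14\langle A(g-g'),g-g'\rangle$, for which $\log\E e^f=-\log\det(1\mp A/2)$.
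\end{proof}

\section{Function Spaces and the Deterministic Theory}\label{spaces}

The spaces of \cite{HTT} are defined by
\[
\|f\|_{X^s}^2=\sum_n\langle n\rangle^{2s}\|e^{it|n|^2}\hat f(t,n)\|_{U^2}^2,\qquad
\|f\|_{Y^s}^2=\sum_n\langle n\rangle^{2s}\|e^{it|n|^2}\hat f(t,n)\|_{V^2}^2,
\]
and by restriction on intervals. One has $X^s\subset Y^s\subset V^2_\Delta H^s\subset L^\infty H^s$. In this section $I=[t_0,t_1]$ has length at most $1$. We set
\[
\|f\|_{\mathsf N^s(I)}=\sup_{\|h\|_{Y^{-s}}\le1}\Big|\int_I\!\int f\bar h\Big|,\qquad
\|f\|_{Z(I)}^{12}=\sum_NN^{-1}\|f_N\|_{L^{12}(I\times\T^3)}^{12}.
\]
By \cite[Proposition 2.11]{HTT},
\begin{equation}\label{duh}
\|f\|_{X^s(I)}\lesssim\|f(t_0)\|_{H^s}+\|\LL f\|_{\mathsf N^s(I)}.
\end{equation}
For a cube $C\subset\Z^3$ of side $N$ and $p>\frac{10}3$, the Strichartz estimates of \cite{KV} give
\begin{equation}\label{str}
\|P_Cf\|_{L^p(I\times\T^3)}\lesssim N^{\frac32-\frac5p}\|P_Cf\|_{Y^0}.
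\end{equation}
In particular $\|f\|_Z\lesssim\|f\|_{X^1}$.

\begin{proposition}[Ionescu--Pausader \cite{IP}]\label{IPprop}
For every $A$ there are $\tau_0,\ep_0,B>0$ with the following property. If $f$ is smooth, $|I|\le\tau_0$, $\|f(t_0)\|_{H^1}\le A$ and $\|\LL f-F(f)\|_{\mathsf N^1(I)}\le\ep_0$, then $\|f\|_{X^1(I)}\le B$.
\end{proposition}

For exact solutions this is Theorem 6.1 and Proposition 3.3 of \cite{IP}. The stability result there, Proposition 3.4, gives the general case by continuity in $t_1$.

Fix $\sigma\in(\frac34,1-\alpha)$. For a linear solution $z$, let $[z]$ be the least constant such that, for all dyadic $M,N$, all $I$ and all $h$,
\begin{gather}
\|z_M\|_\infty\le[z]M^{-\sigma},\label{z1}\\
\Big\|P_{\le N}\Big(z_M\bar h-\int z_M\bar h\Big)\Big\|_{L^2(I\times\T^3)}+\|P_{\le N}(z_Mh)\|_{L^2(I\times\T^3)}\le[z]M^{-\sigma-\frac12}N^{\frac12}\|h\|_{Y^0}.\label{z2}
\end{gather}

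\begin{lemma}\label{zlem}
Almost surely $[z]<\infty$, and $[z_{>J}]\to0$ as $J\to\infty$ dyadically.
\end{lemma}
\begin{proof}
By \eqref{sup}, $\E\|z_M\|_\infty\lesssim M^{\alpha-1}\sqrt{\log2M}$. This handles \eqref{z1}, and \eqref{z2} for $N\ge M$.

Let $N<M$ and first take $h=e^{it\Delta}h_0$. The space-time Fourier coefficients of $z_M\bar h$ at $(\ell,m)$, $0<|\ell|\le2N$, are obtained from those of $\bar h_0$ by a matrix $\sum_{|n|\sim M}b_ng_nA_n$. Each $A_n$ has at most one nonzero entry, of size at most $1$, in every row and column. So $\sum A_nA_n^*$ and $\sum A_n^*A_n$ are diagonal. The entries of the first are $O(M^2)$, since $|n|^2-|n-\ell|^2=m$ confines $n$ to a plane. Those of the second are $O(N^3)$. For $z_Mh$ the plane is replaced by a sphere, and $\ell=0$ is allowed.

The expected norm of a Gaussian series $\sum g_nB_n$ of matrices of dimension at most $D$ is $\lesssim\sqrt{\log 2D}\,(\|\sum B_nB_n^*\|+\|\sum B_n^*B_n\|)^{1/2}$, see \cite{Tr}. Up to a logarithm this gives
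\[
M^{\alpha-\frac52}(M+N^{\frac32})\lesssim M^{\alpha-\frac32}N^{\frac12}.
\]
The bound passes to $h\in U^2_\Delta L^2$ atom by atom. Logarithmic interpolation \cite[Proposition 2.20]{HHK} with the trivial bound on $U^4_\Delta L^2$ extends it to $V^2_\Delta L^2$ at the cost of another logarithm. Summing in $M$ and $N$, we get $\E[z]<\infty$ and $\E[z_{>J}]\lesssim J^{-c}$.
\end{proof}

\section{Almost sure global well-posedness for the gauged problem}

Theorem \ref{main2} rests on two propositions. The first is the heart of the paper.

\begin{proposition}\label{key}
Given $R,T\ge1$ there is $E_0=E_0(R,T,\alpha,C_0)$ such that the following holds. Let $(b_n)$ be finitely supported and satisfy \eqref{coef}. Let $E\ge E_0$, let $M\ge E^2$ be dyadic and let $0\le\tau\le T$. Then
\[
\pr\Big(\Omega_R\cap\Big\{\sup_{[0,\tau]}\EE\le E\Big\}\cap\big\{\Gamma_M(\tau)\le-EM^{-\kappa/2}\big\}\Big)\le e^{-M}.
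\]
\end{proposition}

\begin{proposition}\label{nonlin}
Let $1\le s<\sigma+\frac12$. There is $\theta>0$ such that the following holds on intervals with $|I|\le1$. Let $z,z'$ be linear solutions, and put
\[
A=1+[z]+[z']+\|v\|_{X^1}+\|v'\|_{X^1},\qquad\eta=|I|^\theta+\|v\|_Z+\|v'\|_Z .
\]
Then
\begin{align}
\|\NN(z+v)-F(v)\|_{\mathsf N^1}&\lesssim|I|^\theta A^5,\label{na}\\
\|\NN(z+v)\|_{\mathsf N^s}&\lesssim\eta A^4(A+\|v\|_{X^s}),\label{nb}\\
\|\NN(z+v)-\NN(z'+v')\|_{\mathsf N^1}&\lesssim\eta A^4([z-z']+\|v-v'\|_{X^1}).\label{nc}
\end{align}
\end{proposition}

Proposition \ref{key} occupies Sections \ref{aux}--\ref{proofkey}, and Proposition \ref{nonlin} is proved in Section \ref{proofnonlin}.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $(b_n)$ be finitely supported, let $\omega\in\Omega_R$ and let $E$ be large. Suppose that $\EE$ first reaches $E$ at a time $t_*\le T$. We have $\EE(0)\lesssim R^6$ and
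\[
\sum_{M<E^2}|\Gamma_M(t_*)|\lesssim RE^{\frac12}\sum_{M<E^2}M^{\frac14-\frac\kappa2}\lesssim RE^{1-\kappa}.
\]
By \eqref{energy}, $\Gamma_M(t_*)\le-2EM^{-\kappa/2}$ for some $M\ge E^2$. On $[0,t_*]$ we have $|\Gamma_M'|\le|\langle\NN(u),\Delta z_M\rangle|\lesssim REM^{5/4}$. So the event in Proposition \ref{key} occurs when $\tau$ is $t_*$ rounded down to a multiple of $M^{-3}$. Summing over $M$ and $\tau$,
\begin{equation}\label{tight}
\pr\Big(\sup_{[0,T]}\EE\ge E\Big)\lesssim R^{-1}+Te^{-E}\qquad\text{for }E\ge E_1(R,T).
\end{equation}

For general $(b_n)$, let $v^J$ correspond to the datum $\phi^\omega_{\le J}$. The bound \eqref{tight} is uniform in $J$. By Fatou's lemma, for almost every $\omega$ there is a subsequence along which $v^J$ is bounded in $L^\infty([0,T];H^1)$. Fix such an $\omega$ for which Lemma \ref{zlem} holds along a sequence $\sigma\uparrow1-\alpha$.

Consider a short interval $I=[t_0,t_1]$. As long as $\|\LL v^J-F(v^J)\|_{\mathsf N^1(I)}\le\ep_0$, Proposition \ref{IPprop} gives $\|v^J\|_{X^1(I)}\le B$. Then \eqref{na} improves the first bound to $\ep_0/2$, provided $|I|$ is small independently of $J$. By continuity in $t_1$, the subsequence is bounded in $X^1([0,T])$.

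For any two of its members we can therefore split $[0,T]$ into a bounded number of intervals on which $\eta A^4$ is small. By \eqref{duh}, \eqref{nb} and \eqref{nc}, the subsequence is bounded in $X^s$ for every $s<\frac32-\alpha$ and is Cauchy in $X^1$. So it converges in all these spaces, and its limit gives the solution. Uniqueness follows from \eqref{nc} by the same subdivision.
\end{proof}

\section{Auxiliary lemmata and further notation}\label{aux}

We begin with a Morawetz estimate for approximate conservation laws.

\begin{lemma}\label{MA}
Let a function $\rho\ge1$, vector fields $\mm,\jj,\ff$ and matrix fields $\bK=\bK^T$, $\bB$ be smooth on $I\times\T^3$, $|I|\le T$. Suppose that
\begin{gather}
\partial_t\rho+\dv\mm=\dv\jj,\qquad\partial_t\mm+\dv(\bK-\nabla^2\rho)=\ff+\dv\bB,\label{cons}\\
\Sigma:=\bK-\rho^{-1}(\mm\otimes\mm+\nabla\rho\otimes\nabla\rho)\ge0.\notag
\end{gather}
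Suppose also that $E\ge1$ and that at each time
\[
\int\rho\le C_1,\qquad\int\tr\bK+\|\ff\|_1\le C_1E,\qquad E^{\frac12}\|\jj\|_6+\|\bB\|_{W^{-1,3}}\le c,
\]
with $c=c(C_1)$ small. Then $\iint(\rho\det\Sigma)^{1/3}\lesssim_{C_1,T}E$.
\end{lemma}

\begin{proof}
The mean $\bar\rho$ is constant in time. The periodic Monge--Amp\`ere equation
\[
\det\Psi=\rho/\bar\rho,\qquad\Psi=\mathrm{Id}+\nabla^2\vartheta>0,\qquad\textstyle\int\vartheta=0,
\]
has a unique smooth solution, see \cite{CL}. It is smooth in $t$ by the implicit function theorem. Since $\partial_j^2\vartheta\ge-1$, we have $|\nabla\vartheta|\lesssim1$. Also $\int\tr\Psi=3$, and $\dv(\rho\Psi^{-1})=0$ because the cofactor matrix of a Hessian is divergence free.

Write $\Psi^{-1}=(\Psi^{ab})$ and sum over repeated indices. Differentiating the equation twice gives
\[
\partial_{jk}\log\rho=\Psi^{ab}\partial_{ab}\Psi_{jk}-\tr(\Psi^{-1}\partial_j\Psi\,\Psi^{-1}\partial_k\Psi).
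\]
The traces form a nonnegative matrix. Hence
\[
\mathcal Q:=-\int\rho\,\Psi:\nabla^2\log\rho\ge\int\rho\,\Psi^{ab}\partial_a\Psi_{jk}\partial_b\Psi_{jk}\ge\int\frac{|\nabla\Psi|^2}{\tr\Psi}.
\]
Sobolev's inequality for $(\tr\Psi)^{1/2}$, followed by H\"older's inequality, yields
\begin{equation}\label{psi}
\|\Psi\|_3+\|\nabla\Psi\|_{3/2}\lesssim1+\mathcal Q .
\end{equation}

Next let $X=\nabla\vartheta_t$. Differentiating in time gives $\dv(\rho\Psi^{-1}X)=\dv(\jj-\mm)$, so that $\int\rho\Psi^{-1}X\cdot X=\int(\jj-\mm)\cdot X$. With $\tilde X=X+\Psi\mm/\rho$ this reads
\[
\int\mm\cdot X+\int\frac{\Psi\mm\cdot\mm}\rho=\int\big(\rho\Psi^{-1}\tilde X\cdot\tilde X-\jj\cdot\tilde X\big)+\int\frac{\Psi\jj\cdot\mm}\rho .
\]
After completing the square, the right side is at least
\[
-\|\Psi\|_3\|\jj\|_6\big(\|\jj\|_2+\|\mm/\rho\|_2\big)\ge-Cc(1+\mathcal Q).
\]
Finally, $\int(\bK-\nabla^2\rho):\Psi=\int\Sigma:\Psi+\int\Psi\mm\cdot\mm/\rho+\mathcal Q$. Using \eqref{psi} for the term with $\bB$, we obtain
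\begin{align*}
\frac d{dt}\int\mm\cdot\nabla\vartheta&=\int\mm\cdot X+\int(\bK-\nabla^2\rho-\bB):(\Psi-\mathrm{Id})+\int\ff\cdot\nabla\vartheta\\
&\ge\int\Sigma:\Psi+\mathcal Q-Cc(1+\mathcal Q)-CE .
\end{align*}
Now integrate in time, using $|\int\mm\cdot\nabla\vartheta|\lesssim E^{1/2}$ and $\Sigma:\Psi\ge3(\det\Sigma\det\Psi)^{1/3}$.
\end{proof}

The second lemma is local and Euclidean.

\begin{lemma}\label{local}
Let $J$ be a unit interval and $B\subset\R^3$ a cube of side $4$. Let $w$ be smooth on $J\times2B$, with mean $c$ there. Put
\[
e=\iint_{J\times2B}|\nabla w|^2,\qquad S=\iint_{J\times2B}\big(|w|^{20/3}+|\LL w|^{4/3}\big),
\]
and assume $S\le1$. Then
\[
\|w-c\|_{L^2(J\times2B)}\lesssim e^{1/2}+S^{3/4},\qquad\|w-c\|^5_{L^5(J\times B)}\lesssim e^{5/2}+S^{3/2}.
\]
\end{lemma}
\begin{proof}
Take $0\le\chi\in C_c^\infty(2B)$ equal to $1$ on $B$. The total variation of $t\mapsto\int\chi w$ is $\lesssim e^{1/2}+S^{3/4}$. Together with Poincar\'e's inequality this gives the first bound.

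Let $f=\chi(w-c)$, and choose $t_0$ with $\|f(t_0)\|_{H^1}\lesssim e^{1/2}+S^{3/4}$. Write $f=f_1+f_2$, where $f_2$ is the Duhamel integral of $\chi\LL w$ from $t_0$. The forcing of $f_1$ is $[\Delta,\chi](w-c)$. It is supported in $2B$ and has $L^2_{t,x}$ norm $\lesssim e^{1/2}+S^{3/4}$. The $\dot H^{1/2}\to L^5_{t,x}$ Strichartz estimate, the dual of the local smoothing estimate \cite{CS} and the Christ--Kiselev lemma \cite{CK} give $\|f_1\|_5\lesssim e^{1/2}+S^{3/4}$.

On $\R\times\R^3$ the Duhamel operator maps $L^{4/3}_{t,x}$ to $L^{20/7}_{t,x}$, by \cite[Theorem 1.4]{Fo}. So $\|f_2\|_{20/7}\lesssim S^{3/4}$. Also $\|f\|_{20/3}\lesssim S^{3/20}$. Since $|f|^5\lesssim|f_1|^5+|f_2|^{5/4}|f|^{15/4}$, H\"older's inequality finishes the proof.
\end{proof}

\noindent{\bf Notation.} Until the end of Section \ref{proofkey} we fix $R,T,E,M,\tau$ as in Proposition \ref{key}, and a small $\ep>0$. We put
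\[
K=EM^{5/2}\le M^3 .
\]
Implicit constants may depend on $R,T,\alpha,C_0,\ep$. We write $A\la B$ for $A\lesssim M^{C\ep}B$ with an absolute constant $C$. Unless a time is fixed or a domain is indicated, Lebesgue norms are over $[0,\tau]\times\T^3$.

For dyadic $L\le M^2$, let $\mathcal H_L$ be the space of trigonometric polynomials with frequencies $|n|\le16L$, and let $\Pi=P_{\le8L}$. Given a real potential $V(t,x)$ with $|V|\lesssim L^2$, let $\UU(t,t')$ be the unitary propagator of $\LL-\Pi V\Pi$ on $\mathcal H_L$.

The next lemma is an entropy bound of Maurey type. We prove it by the mistake counting argument for the perceptron \cite{No}.

\begin{lemma}\label{cover}
Consider all solutions of $(\LL-\Pi V\Pi)h=f$, $h(0)=0$, with $f(t)\in\mathcal H_L$ and $\|f\|_1\le\Phi$. Restricted to the times in $M^{-30}\Z$, they are covered by $e^{CK\log M}$ balls of radius $CL^3\Phi/K$ in the supremum norm.
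\end{lemma}
\begin{proof}
Let $n=\dim\mathcal H_L\sim L^3$ and $D=2n\Phi/K$. Let $k_x$ be the reproducing kernel of $\mathcal H_L$, so that $k_x(x)=n$. Let $p$ follow the same equation as $h$, with the following corrections. Whenever $|p(t,x)|\ge D$ at some point, subtract $p(t,x)k_x/n$ from $p(t)$.

A correction lowers $\|p(t)\|_2^2$ by $|p(t,x)|^2/n\ge D^2/n$. Between corrections this quantity grows at a rate at most $2D\|f(t)\|_1$, hence by at most $2D\Phi$ in total. So there are at most $K$ corrections, and
\[
\Big\|h(t)-\sum_{t_j\le t}c_j\,\UU(t,t_j)k_{x_j}/n\Big\|_{L^\infty_x}\le D,\qquad|c_j|\le D\sqrt K .
\]
Round $t_j$ upwards, and round $x_j$ and $c_j/D$, on grids of mesh $M^{-30}$. At grid times this changes the sum by at most $D$. It leaves $e^{CK\log M}$ possible sums.
\end{proof}

\begin{lemma}\label{HS}
Let $L=M$ and $V=V_+-\int V_+$, where $V_+\ge0$, $\|V_+\|_{5/3}^{5/3}\lesssim E$ and $\sup_t\|V_+(t)\|_1\lesssim E^{1/2}$. Then $\|\UU(\tau,0)-e^{i\tau\Delta}\|_{HS}^2\lesssim K$.
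\end{lemma}
\begin{proof}
At a fixed time, $\Pi V\Pi$ has trace norm $\lesssim M^3\|V\|_{L^1_x}$ and Hilbert--Schmidt norm $\lesssim M^{3/2}\|V\|_{L^2_x}$. The part of $V_+$ where $V_+>M^{3/4}$ has $L^1$ norm $\lesssim EM^{-1/2}$. By Duhamel's formula, deleting it changes $\UU$ by an operator of trace norm $\lesssim K$ and of operator norm at most $2$. So we may assume $\|V\|_2^2\lesssim EM^{1/4}$.

By Bernstein's inequality,
\[
\|V_N\|_2^2\le\|V_N\|_\infty^{1/3}\|V_N\|_{5/3}^{5/3}\lesssim NE^{7/6}\le NEM^{1/12}.
\]
Only frequencies $\lesssim M$ of $V$ matter, so we may also assume $\|V\|_{L^2H^{-1/2}}^2\lesssim EM^{1/8}$.

Put $O(t)=e^{-it\Delta}\UU(t,0)$ and $B(t)=e^{-it\Delta}\Pi V\Pi e^{it\Delta}$. Then $iO'=BO$ and $\tr B=0$. Therefore
\begin{equation}\label{hs1}
\|O(t)-1\|_{HS}^2=2\re\tr(1-O(t))=2\re\Big(i\int_0^t\tr\big(B(O-1)\big)\Big).
\end{equation}
Split $[0,\tau]$ into $O(M^{3/8})$ intervals $J$ of length at most $M^{-3/8}$. Let $\beta_J$ be the supremum of $\|\int_{J'}B\|_{HS}$ over subintervals $J'\subset J$.

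The entry $(k+\ell,k)$ of $B$ is a constant of size at most $1$ times $\hat V(t,\ell)e^{it(2k\cdot\ell+|\ell|^2)}$. Let $k$ move along the axis of the largest coordinate of $\ell$. Then the time frequency runs through a progression of step $\sim|\ell|$, and there are $O(M^2)$ such lines. Bessel's inequality gives
\[
\sum_J\beta_J^2\lesssim M^2\sum_{\ell\ne0}\big(M^{-\frac38}+|\ell|^{-1}\big)\int_0^\tau|\hat V(t,\ell)|^2dt\lesssim EM^{\frac{17}8}.
\]
Let $Y=\sup_t\|O(t)-1\|_{HS}$. On each $J$, write $O$ in \eqref{hs1} as its value at the left endpoint plus the integral of $O'$. This gives
\[
Y^2\lesssim\sum_J\beta_J\Big(Y+\int_J\|B\|_{HS}\Big)\lesssim E^{\frac12}M^{\frac{17}{16}}\Big(M^{\frac3{16}}Y+M^{-\frac3{16}+\frac32+\frac18}E^{\frac12}\Big)=K^{\frac12}Y+K.\qedhere
\]
\end{proof}

\section{The Deterministic Building Blocks}

Call $\omega$, or the corresponding solution, \emph{admissible} if $\omega\in\Omega_R$ and $\EE\le E$ on $[0,\tau]$. All solutions in this section are admissible. Put
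\[
G=\NN(u),\qquad y=\sum_{N\ge E^2}z_N,\qquad w=u-y,
\]
so that $\LL w=G$. At each time,
\begin{equation}\label{basic}
\begin{gathered}
\|u\|_2\lesssim1,\qquad\gamma\lesssim E^{1/2},\qquad\|G\|_{6/5}\lesssim E^{5/6},\\
\|v\|_{H^1}^2+\|v\|_6^6+\|w\|_{H^1}^2+\|w\|_6^6\lesssim E,\\
\|w_N\|_3\lesssim E^{1/3}N^{-1/2},\qquad\|G_{>N}\|_1\lesssim EN^{-1/2}.
\end{gathered}
\end{equation}
For the last bound write $\delta_hf=f(\cdot-h)-f$ and note that $\|\delta_hG\|_1\lesssim E^{2/3}\|\delta_hu\|_3\lesssim E|h|^{1/2}$.

\subsection{A space-time estimate}

\begin{proposition}\label{mor}
We have $\|u\|_{20/3}^{20/3}\lesssim E$. Moreover, let $\mathsf A$ be the average over a box of fixed size centered at $(t,x)$, and let $\mathfrak e=\min_{\lambda\in\C^3}\mathsf A|\nabla w-\lambda u|^2$. Then
\begin{equation}\label{mor2}
\iint(\mathsf A|u|^2)^{7/3}\mathfrak e^{1/3}\lesssim E,
\end{equation}
where we integrate over the points whose box lies in $[0,\tau]\times\T^3$.
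\end{proposition}

\begin{proof}
We build a triple $(\rho,\mm,\bK)$ to which Lemma \ref{MA} applies. Call the two left sides in \eqref{cons} the \emph{sources} of a triple. For $a\in\R^3$ and $\lambda\in\C$, define its \emph{form}
\[
\mathfrak q(a,\lambda)=\tfrac14\bK a\cdot a-\re\big(\bar\lambda\,a\cdot(\nabla\rho+i\mm)\big)+|\lambda|^2\rho .
\]
The sources and the form are linear in the triple, and $\min_\lambda\mathfrak q=\frac14\Sigma a\cdot a$. In this proof norms are taken at a fixed time, and sums run over dyadic $N\ge E^2$.

\smallskip\noindent{\bf Step 1: the main triple.} Let $\{G,f\}=\re(\bar G\nabla f-\bar f\nabla G)$. By polarizing the local conservation laws, the triple
\[
\mathsf T(f,g)=\big(\re(\bar fg),\ \im(\bar f\nabla g+\bar g\nabla f),\ 2\re(\nabla\bar f\otimes\nabla g+\nabla\bar g\otimes\nabla f)\big)
\]
has sources $\im(\bar f\LL g+\bar g\LL f)$ and $\{\LL f,g\}+\{\LL g,f\}$. Set
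\[
(\rho_0,\mm_0,\bK_0)=(2,0,0)+\mathsf T(w,w)+2\sum\mathsf T(w_{>8N},z_N).
\]
Since $\im(\bar uG)=0$ and $\{G,u\}=-\frac23\nabla|u|^6$, its sources are
\begin{equation}\label{src}
-2\sum\im(\bar z_NG_{\le8N})\qquad\text{and}\qquad-\tfrac43\nabla|u|^6-2\sum\{G_{\le8N},z_N\}.
\end{equation}
We have $\rho_0=|u|^2+\varsigma$ and $\frac12(\nabla\rho_0+i\mm_0)=\bar u\nabla w+\iota$, where
\[
\varsigma=2-|y|^2-2\sum\re(\bar z_Nw_{\le8N}),\qquad\iota=\sum(\bar w_{>8N}\nabla z_N-\bar z_N\nabla w_{\le8N}).
\]
As $\|w_{\le8N}\|_\infty\lesssim E^{1/6}N^{1/2}$, we have $1\le\varsigma\le3$ for large $E$. By \eqref{basic}, $\|\iota\|_3\lesssim E^{1/3}\sum N^{-1/4}\lesssim E^{-1/6}$. We replace $\bK_0$ by
\[
\bK_1=4\re(\nabla\bar w\otimes\nabla w)+\big(\tfrac43|u|^6+4|\iota|^2\big)\mathrm{Id}.
\]
The form of $(\rho_0,\mm_0,\bK_1)$ then satisfies
\begin{equation}\label{form}
\mathfrak q(a,\lambda)\ge|a\cdot\nabla w-\lambda u|^2+\tfrac13|u|^6|a|^2 .
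\end{equation}
This replacement removes $\nabla|u|^6$ from \eqref{src} and adds a term $\dv\bB_1$. Here $\bB_1$ consists of $4|\iota|^2\mathrm{Id}$ and of the products of $\nabla w_{N'}$ and $\nabla z_N$ with $N'>8N$, which have frequency $\sim N'$. Since $L^{3/2}\subset W^{-1,3}$,
\[
\|\bB_1\|_{W^{-1,3}}\lesssim\|\iota\|_3^2+\sum_N\sum_{N'>8N}N^{1/4}\|w_{N'}\|_3\lesssim E^{-1/6}.
\]

\smallskip\noindent{\bf Step 2: the sources.} Split $G_{\le8N}=G'_N+G''_N$ with $G'_N=G_{\le\sqrt N}$. By \eqref{basic} and Bernstein's inequality,
\[
\|G'_N\|_6\lesssim NE^{5/6},\qquad\|G'_N\|_{3/2}\lesssim N^{1/4}E^{5/6},\qquad\|G''_N\|_1\lesssim EN^{-1/4}.
\]
The terms of \eqref{src} that contain $G_N'$ have frequency $\sim N$. They can thus be written as $\dv\jj$ and $\dv\bB_2$, with
\[
\|\jj\|_6\lesssim E^{5/6}\sum N^{-3/4}\lesssim E^{-2/3},\qquad\|\bB_2\|_{3/2}\lesssim E^{5/6}\sum N^{-1/2}\lesssim E^{-1/6}.
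\]
Also $\sum\|\{G_N'',z_N\}\|_1\lesssim E\sum N^{-\kappa/2}\lesssim E$, so these terms go into $\ff$. There remain the mass sources $s_N=-2\im(\bar z_NG_N'')$. They have frequency $\lesssim N$ and satisfy $\|s_N\|_1\lesssim EN^{-1-\kappa/2}$.

\smallskip\noindent{\bf Step 3: cancelling $s_N$.} Let $p_N=e^{-N^{-2}\Delta}s_N$ and $p_N^\pm=\frac12\big((p_N^2+N^{-4})^{1/2}\pm p_N\big)$. These functions are smooth, $p_N^\pm\ge0$, and $\|p_N^\pm\|_1\lesssim EN^{-1-\kappa/2}$. With $h=|t-t'|+N^{-2}$, $I^-=[0,t]$ and $I^+=[t,\tau]$, put
\[
\nu_N^\pm(t)=\int_{I^\pm}e^{h\Delta}p_N^\pm(t')\,dt',\qquad\pi_N^\pm(t)=\int_{I^\pm}h^{-1}e^{h\Delta}p_N^\pm(t')\,dt' .
\]
The triple $(\nu_N^\pm,\ \pm\nabla\nu_N^\pm,\ 2\nabla^2\nu_N^\pm+\pi_N^\pm\mathrm{Id})$ has sources
\[
\mp e^{N^{-2}\Delta}p_N^\pm\qquad\text{and}\qquad\nabla\big(\pi_N^\pm-e^{N^{-2}\Delta}p_N^\pm\big).
\]
The two mass sources add up to $-s_N$. The momentum sources have $L^1$ norm $\lesssim EN^{-\kappa/2}$, and $\int(\nu_N^\pm+\pi_N^\pm)\lesssim E/N$. The Euclidean heat kernel $\mathsf g$ at time $h$ satisfies $2\nabla^2\mathsf g+h^{-1}\mathsf g\,\mathrm{Id}=2\nabla\mathsf g\otimes\nabla\mathsf g/\mathsf g$. So by linearity the forms of these triples are nonnegative.

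Add them to $(\rho_0,\mm_0,\bK_1)$, for the finitely many $N$ with $z_N\ne0$. For large $E$ the sum satisfies $\rho\ge1+|u|^2$, \eqref{form} and all the hypotheses of Lemma \ref{MA}. Since $\Sigma\ge|u|^6\mathrm{Id}$, the first claim follows.

The average of the sum under $\mathsf A$ also satisfies the hypotheses of the lemma. For it, \eqref{form} gives $\Sigma\ge(\mathsf A|u|^2)^3\mathrm{Id}$ and $\tr\Sigma\ge\mathfrak e$. Thus $\rho\det\Sigma\gtrsim(\mathsf A|u|^2)^7\mathfrak e$, which is \eqref{mor2}.
\end{proof}

\subsection{The forcing by high frequencies}

Let $N_*\sim M^{65/56}$ be dyadic, and put
\begin{equation}\label{flat}
u^\flat=u-v_{>N_*},\qquad H=P_M\big(F(u)-F(u^\flat)\big).
\end{equation}
Let $r=2\pi/\lceil M^{1-\ep}\rceil$. Partition space-time into \emph{cells} $Q=J\times B$, where $|J|=r^2$ and $B$ is a cube of side $r$. We write $F_1(u)=3|u|^4$ and $F_2(u)=2|u|^2u^2$ for the derivatives of $F$ in $u$ and $\bar u$.

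\begin{proposition}\label{high}
There is a family of $O(K)$ cells, called bad, outside which the $L^1$ norm of $H$ is $\la EM^{-5/4}$.
\end{proposition}

\begin{proof}
Since $\|H(t)\|_1\lesssim E$, we may ignore the times within $3r^2$ of $0$ or $\tau$. Let $w^\sharp=w_{>N_*}=v_{>N_*}$ and $w^\flat=w-w^\sharp$, so that $u^\flat=y+w^\flat$. Taylor's formula gives
\[
F(u)-F(u^\flat)=F_1(u^\flat)w^\sharp+F_2(u^\flat)\overline{w^\sharp}+O\big((|u^\flat|+|w^\sharp|)^3|w^\sharp|^2\big).
\]
Under $P_M$ we may replace $F_j(u^\flat)$ by $P_{>N_*/4}F_j(u^\flat)$, which is an average of increments. Tails of kernels contribute $O(M^{-100})$ throughout this proof, and we omit them.

The increments of $y$ contribute $\la EN_*^{-7/4}$ to $\|H\|_1$. The rest of $\iint_Q|H|$ is bounded by an average, over $|h|\le M^\ep/N_*$, of
\[
I_Q=\iint_{J\times2B}\big(|u^\flat|+|u^\flat(\cdot-h)|+|w^\sharp|\big)^3\big(|\delta_hw^\flat|+|w^\sharp|\big)|w^\sharp| .
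\]

Rescale by $f\mapsto r^{1/2}f(r^2t,rx)$, keeping the same names. Cells now have unit size and $I_Q$ is divided by $r^{5/2}$. Also $|y|\lesssim r^{1/2}$, and $N_*$ becomes $\tilde N=rN_*\gtrsim r^{-9/56}$. Let $c,e,S$ be the quantities of Lemma \ref{local} on $Q^*=J\times8B$, and put
\[
\mathfrak e_Q=\min_{\lambda\in\C^3}\iint_{Q^*}|\nabla w-\lambda u|^2\le e,\qquad
m_Q=e+r^{-1/3}\Big(S+\|u\|_{L^2(Q^*)}^{14/3}\mathfrak e_Q^{1/3}\Big).
\]
In the original variables $|G|^{4/3}\lesssim|u|^{20/3}+E$. So \eqref{basic} and Proposition \ref{mor}, with the box $[-r^2,r^2]\times[-5r,5r]^3$, give
\[
\sum_Qr^2m_Q\lesssim E .
\]
Call $Q$ bad if $m_Q>r^{1/2}$. There are $\lesssim Er^{-5/2}\le K$ bad cells. For the other cells we claim that, in the rescaled variables,
\begin{equation}\label{good}
I_Q\la r^{3/4}m_Q .
\end{equation}
This suffices, since $\sum_Qr^{5/2}r^{3/4}m_Q\lesssim Er^{5/4}$.

Let $m=m_Q\le r^{1/2}$, so that $S\le r^{1/3}m\le r^{5/6}$. By Lemma \ref{local},
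\[
\|w-c\|_{L^5(J\times4B)}^5\lesssim r^{3/4}m,\qquad\|u-c\|_{L^2(Q^*)}\lesssim r^{1/4},\qquad|c|\lesssim S^{3/20}\le r^{1/8}.
\]
The first bound is inherited by $w^\flat-c$, $\delta_hw^\flat$ and $w^\sharp$ on $J\times3B$. Moreover $\|\delta_hw^\flat\|_{L^2(J\times2B)}\la\tilde N^{-1}m^{1/2}$. Finally, $w^\sharp$ is the convolution of $\nabla w$ with a rapidly decaying kernel of mean zero and of $L^1$ norm $O(\tilde N^{-1})$. Hence, for every $\xi\in\C^3$ with $|\xi|\lesssim1$,
\[
I_Q\la r^{3/4}m+(|c|+r^{1/2})^3\tilde N^{-2}m^{1/2}\|\nabla w-\xi\|_{L^2(Q^*)} .
\]
If $|c|\le Cr^{1/4}$, the choice $\xi=0$ proves \eqref{good}.

Otherwise $\|u\|_{L^2(Q^*)}\sim|c|$, and the minimizer in $\mathfrak e_Q$ satisfies $|\lambda|\lesssim m^{1/2}/|c|$. With $\xi=\lambda c$ we get
\[
\|\nabla w-\xi\|_{L^2(Q^*)}\lesssim\mathfrak e_Q^{1/2}+m^{1/2}r^{1/4}/|c| .
\]
Now $|c|^2r^{1/4}\lesssim r^{1/2}$, and
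\[
|c|^3m^{\frac12}\mathfrak e_Q^{\frac12}=\big(|c|^{\frac{14}3}\mathfrak e_Q^{\frac13}\big)^{\frac9{14}}\mathfrak e_Q^{\frac27}m^{\frac12}\lesssim r^{\frac3{14}}m^{\frac{10}7}\le r^{\frac37}m .
\]
Since $\tilde N^{-2}\lesssim r^{9/28}$ and $\frac37+\frac9{28}=\frac34$, we obtain \eqref{good}.
\end{proof}

\subsection{The difference of two solutions}

Let $q_0=M^{-45/13}$ and $q_0\le q\le M$. Two admissible solutions $u,u^*$ are called \emph{$q$-close} if
\begin{gather}
|b_n||g_n-g_n^*|\le M^{-10}\quad\text{for }|n|\le M^{5/6},\label{frozen}\\
\|P_N(v-v^*)\|_\infty\le qN^3+M^{\ep-5/8}\quad\text{for all }N.\label{close}
\end{gather}
We linearize around $u^*$ at a frequency $L$, in two situations.
\begin{itemize}
\item {\bf Case 1:} $M^{5/8}\le L\le M^2$. In this case we set $u^\flat=u$ and $H=0$.
\item {\bf Case 2:} $L=M$ and $q\la q_0$, with $u^\flat$ and $H$ as in \eqref{flat}.
\end{itemize}
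Let $a=u^{*\flat}$ at the points where $|u^{*\flat}|^4\le M^{-\ep}L^2$ and $2L^{-2}\le t\le\tau-2L^{-2}$. Let $a=0$ elsewhere. Let $\varphi\ge0$ be a standard space-time mollifier supported in $|t|\le L^{-2}$, $|x|\le L^{-1}$. Define
\[
V_+=\varphi*F_1(a),\qquad V=V_+-\int V_+,\qquad W=\varphi*F_2(a),\qquad\DD=(2\Delta)^{-1}\tilde P_L .
\]
These depend on $u^*$ and not on $u$. The kernel of $\DD$ has $L^1$ norm $O(L^{-2})$.

\begin{proposition}\label{lin}
Let $u,u^*$ be $q$-close. Put $d=u-u^*$, $\tilde H=H-H^*$ and $\beta=\Pi(W\DD\bar d_L)$. Then $\beta$ vanishes at $t=0$ and $t=\tau$, $\|\beta\|_\infty\lesssim M^{-\ep}\|d_L\|_\infty$, and
\[
(\LL-\Pi V\Pi)(d_L-\beta)=f+\tilde H+\Pi\big(W\DD\overline{\tilde H}\big).
\]
Here $\|f\|_1\la Eq^{5/18}$ in Case 1, and $\|f\|_1\la EM^{-5/4}$ in Case 2.
\end{proposition}

\begin{proof}
The claims about $\beta$ follow from the definition of $W$. Write
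\[
d^\flat=u^\flat-u^{*\flat}=\zeta+\sum_Ne_N,\qquad\zeta=z-z^*,\qquad e_N=P_N(d^\flat-\zeta).
\]
Then $d^\flat_L=d_L$, and \eqref{frozen} gives $\|\zeta\|_\infty\lesssim M^{-5/8}$. By \eqref{basic} and \eqref{close},
\[
\sup_t\big(\|d(t)\|_2+\|d^\flat(t)\|_2\big)\la M^{-\frac58}+\sum_N\min(qN^3,E^{\frac12}N^{-1})\lesssim M^{-\frac58}+M^{\frac3{16}}q^{\frac14}=:\delta .
\]
Let $\Phi_N=\min(q^{9/10}N^{8/5},N^{-5/7})$. In Case 2 we have $e_N=0$ for $N>2N_*$, and for those $N$ we put $\Phi_N=0$ instead. Let $\Phi=(\sum_N\Phi_N^{1/2})^2$. Call a function \emph{negligible} if its $L^1$ norm is
\[
\la E\big(\Phi+M^{-5/4}+L^{-3/4}\delta\big).
\]
In Case 1, $\Phi\lesssim q^{5/18}$, and the other two terms are no larger because $q\ge q_0$ and $L\ge M^{5/8}$. In Case 2, $\Phi\la M^{-81/26+13/7}\le M^{-5/4}$ and $\delta\la M^{-5/8}$. So it is enough to show that $f$ is negligible.

\smallskip\noindent{\bf Step 1: a H\"older estimate.} We use three terms.
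\begin{itemize}
\item $U$ is \emph{tame} if $\|U\|_6^6+\|U\|_{20/3}^{20/3}\la E$. By Proposition \ref{mor}, $u$, $v$ and their projections are tame.
\item $Y$ is \emph{$N$-small} if $Y=Y_1+Y_2$, with $Y_1$ tame, $\|Y_1\|_2\la E^{1/2}/N$ and $\|Y_2\|_\infty\la N^{-3/4}$.
\item An \emph{$N$-remainder} is a function bounded pointwise by an average of products $|U|^3|Y|$, with $U$ tame and $Y$ $N$-small.
\end{itemize}
Let $N'\le8N$ and suppose $qN'^3\ge M^{-5/8}$. Interpolating $L^2$ with $L^\infty$ and with $L^{20/3}$,
\[
\|e_{N'}\|_{20}\la(qN'^3)^{\frac9{10}}(E^{\frac12}/N')^{\frac1{10}},\qquad\|e_{N'}\|_{40/11}+\|Y_1\|_{40/11}\la E^{\frac{11}{40}}N'^{-\frac5{14}}.
\]
H\"older's inequality with the exponents $(\frac{20}9,2,20)$ and $(\frac{20}9,\frac{40}{11},\frac{40}{11})$ gives
\begin{equation}\label{h1}
\|U^3Y_1e_{N'}\|_1\la E\Phi_{N'} .
\end{equation}
If $qN'^3<M^{-5/8}$, then $e_{N'}$, like $\zeta_{N'}$, is $\la\delta$ in $L^\infty$, while $\|U^3Y_1\|_1\la E/N$. Finally, $\|U^3Y_2d^\flat_{N'}\|_1\la E^{1/2}N^{-3/4}\delta$. So for every $N$-remainder $X$, every $N'\le8N$ and every $h$,
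\begin{equation}\label{h2}
\|X\,d^\flat_{N'}(\cdot-h)\|_1\la E\big(\Phi_{N'}+N^{-3/4}\delta\big).
\end{equation}

\smallskip\noindent{\bf Step 2: remainders.} The function $\delta_hu^{*\flat}/(1+N|h|)$ is $N$-small. Hence $\delta_hF_j(u^{*\flat})/(1+N|h|)$ and $P_{>N/8}F_j(u^{*\flat})$ are $N$-remainders.

For increments in time, pair the equation for $v$ with $v(t)-v(t')$ and integrate from $t'$ to $t$. By \eqref{basic} this gives $\|v(t)-v(t')\|_2^2\lesssim E|t-t'|$. Also $|z(t)-z(t')|\lesssim|t-t'|^{3/8}$. The part of $u^{*\flat}$ that was discarded in defining $a$ has $L^2$ norm $\la E^{1/2}/L$, by the $L^6$ bound and the mass bound. Thus $u^{*\flat}$ minus any translate of $a$ by a point of $\operatorname{supp}\varphi$ is $L$-small. So is $u^*-u^{*\flat}$. It follows that
\[
F_1(u^{*\flat})-\gamma^*-V,\qquad F_2(u^{*\flat})-W,\qquad L^{-1}\nabla W,\qquad L^{-2}\LL W
\]
are $L$-remainders.

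If $a_1,a_2$ are translates of $a$, then $L^{-2}|a_1|^4|a_2|^4$ is an $L$-remainder too. Indeed $U=|a_1|+|a_2|\lesssim L^{1/2}$, so $L^{-2}U^5\lesssim\min(U,U^3/L)$ is $L$-small.

\smallskip\noindent{\bf Step 3: linearization.} We have
\[
\LL d_L=P_L\big(F(u^\flat)-F(u^{*\flat})\big)-\gamma^*d_L-(\gamma-\gamma^*)u_L+\tilde H .
\]
The term $(\gamma-\gamma^*)u_L$ is negligible, since $|\gamma-\gamma^*|\la E^{1/2}\delta$ and $\|u_L(t)\|_1\lesssim E^{1/2}L^{-3/4}$. Next, with $F_j=F_j(u^{*\flat})$ and a tame $U\ge0$,
\[
F(u^\flat)-F(u^{*\flat})=F_1d^\flat+F_2\overline{d^\flat}+O(U^3|d^\flat|^2).
\]
In the quadratic term, $\zeta$ and the $e_N$ with $qN^3<M^{-5/8}$ contribute $\la E^{1/2}M^{-5/4}$. The other $e_N$ contribute $\la E\Phi$, by \eqref{h1} with $Y_1=e_N$ and the triangle inequality in $L^2(U^3dx\,dt)$.

The commutator
\[
[P_L,F_1]d^\flat=\sum_{N\le8L}[P_L,F_1]d^\flat_N+\sum_{N>8L}P_L\big((P_{>N/8}F_1)\,d^\flat_N\big)
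\]
is negligible by \eqref{h2} and Step 2. Here we use that $[P_L,F_1]g$ is the integral of $(\delta_hF_1)\,g(\cdot-h)$ against the kernel of $P_L$. The same holds for $F_2$. Since $\Pi P_L=P_L$, another application of \eqref{h2} and Step 2 gives
\begin{equation}\label{lin1}
\LL d_L=\Pi(Vd_L+W\bar d_L)+\tilde H+f_0,\qquad f_0\text{ negligible}.
\end{equation}

\smallskip\noindent{\bf Step 4: normal form.} From $\LL\bar g=2\Delta\bar g-\overline{\LL g}$ we get
\[
(\LL-\Pi V\Pi)\beta=\Pi\Big(W\bar d_L+(\LL W)\DD\bar d_L+2\nabla W\cdot\nabla\DD\bar d_L-W\DD\overline{\LL d_L}-V\Pi\beta\Big).
\]
Subtract this from \eqref{lin1}. The terms $W\bar d_L$ cancel, and the terms with derivatives of $W$ are negligible by \eqref{h2}.

Insert \eqref{lin1} into $W\DD\overline{\LL d_L}$. The part with $\tilde H$ appears in the statement, and the part with $f_0$ is negligible because $|W|\lesssim L^2$. What remains, including $V\Pi\beta$, is bounded by averages of $L^{-2}|a_1|^4|a_2|^4$ times translates of $|d_L|$. It is negligible by Step 2 and \eqref{h2}.
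\end{proof}

\section{Proof of Proposition \ref{key}}\label{proofkey}

We identify $\omega$ with the finite vector of those $g_n$ for which $b_n\neq0$. Suppose that the event in the proposition has probability greater than $e^{-M}$. We pass to smaller and smaller subsets $\BB$ of it, keeping $\log(1/\pr(\BB))\la K$. On the last one we show that the average of $\Gamma_M(\tau)$ is too small.

\subsection{Freezing the low modes}
On $\Omega_R$ we have $|b_ng_n|\lesssim1$, and there are $O(M^{5/2})$ frequencies with $|n|\le M^{5/6}$. By the pigeonhole principle there is a subset $\BB$ of probability at least $e^{-CK\log M}$ on which \eqref{frozen} holds for all pairs. By Bernstein's inequality, all pairs in $\BB$ are then $M$-close.

\subsection{Improving the closeness}
Suppose that all pairs in $\BB$ are $q$-close, and fix $u^*\in\BB$. For $M^{5/8}\le L\le M^2$ apply Case 1 of Proposition \ref{lin}. For $L<M^{5/8}$ use instead $V=0$, $\beta=0$ and $f=P_L(G-G^*)$, for which $\|f\|_1\lesssim E$. In both cases
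\[
d_L(t)=\beta(t)+\UU(t,0)P_L(\phi^\omega-\phi^{\omega^*})+h(t),
\]
where $h$ is as in Lemma \ref{cover} and $\UU$ depends only on $L$ and $u^*$.

Apply Lemma \ref{cover} and the pigeonhole principle for each $L\le M^2$. At the cost of a factor $e^{-CK\log^2M}$ in probability, we may assume that for any two elements of $\BB$, at the grid times,
\[
|h-h'|\lesssim M^{-5/8}+M^{C\ep-5/2}q^{5/18}L^3 .
\]

Since $\UU$ is unitary and no longer random, $\UU(t,0)P_L\phi^\omega$ is a Gaussian field of variance $\lesssim L^{-9/2}\dim\mathcal H_L\lesssim L^{-3/2}$. By \eqref{sup}, the symmetric convex set
\[
\big\{\|\UU(\cdot,0)P_L\phi^\omega\|_\infty\le M^{\ep/2}L^{-3/4}\text{ for all }L\le M^2\big\}
\]
has probability at least $\frac12$. By Lemma \ref{refine} we may assume that differences of elements of $\BB$ obey six times these bounds. We use this for $L>M^{5/6}/2$, and \eqref{frozen} for smaller $L$.

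Between grid times we use $|\partial_td_L|\lesssim M^8$. Altogether, for all pairs in the new $\BB$ and all $L\le M^2$,
\[
\|P_L(v-v')\|_\infty\lesssim M^{\frac\ep2-\frac58}+\Big(M^{-\ep}+M^{C\ep}(q_0/q)^{\frac{13}{18}}\Big)qL^3 .
\]
For $L>M^2$, \eqref{close} holds with $q_0$ by Bernstein's inequality. So if $q\ge M^{C'\ep}q_0$, with $C'$ a large absolute constant, all pairs are now $M^{-\ep/2}q$-close.

We repeat this $O(1/\ep)$ times. Each repetition replaces $k=\log(1/\pr(\BB))$ by at most $C(k+K\log^2M)$. We arrive at a set $\BB$ with $k\lesssim K\log^2M$ in which all pairs are $q$-close, with $q\la q_0$.

\subsection{Recording the bad cells}
Fix a new $u^*\in\BB$, and take $V,W,\UU$ from Case 2 of Proposition \ref{lin}. There are $O(M^5)$ cells. So at the cost of a factor $e^{-CK\log M}$, we may assume that all elements of $\BB$ have the same bad cells in Proposition \ref{high}.

Divide the bad cells into $\la K$ boxes of duration at most $M^{-2-2\ep}$ and side at most $M^{-1-\ep}$. On a box with center $(t_0,x_0)$, consider the integrals of $H$ against the monomials in $M^2(t-t_0)$ and $M(x-x_0)$ of degree at most $10/\ep$. These are $\la K$ numbers in all, each of size $O(E)$. By the pigeonhole principle we may assume that each varies by at most $M^{-10}$ on $\BB$.

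Taylor's formula on the boxes, and Proposition \ref{high} outside them, now give
\begin{equation}\label{weak}
\Big|\iint(H-H')\bar\psi\Big|\la EM^{-5/4}A\qquad\text{whenever }|\partial_t^j\nabla^l\psi|\lesssim_{j,l}AM^{2j+l}\text{ for all }j,l .
\end{equation}

Let $\xi=-\Delta\tilde P_Mz(\tau)$, so that $\Gamma_M(\tau)=\re\langle v_M(\tau),\xi\rangle$. The Fourier coefficients of $\xi$ are $O(M^{-1/4-\kappa})$ times $g_n$. Hence $\UU(t,\tau)\xi$ is a Gaussian field of variance $\lesssim M^{5/2-2\kappa}$. By \eqref{sup} and Lemma \ref{refine}, we may assume that for all pairs in $\BB$
\[
\psi(t):=\UU(t,\tau)(\xi-\xi')\qquad\text{satisfies}\qquad\|\psi\|_\infty\la M^{5/4-\kappa}.
\]
This is our final set, and $\log(1/\pr(\BB))\la K$.

\subsection{The average of $\Gamma_M$}
Let $u,u'\in\BB$. Subtract the identities of Proposition \ref{lin} for $(u,u^*)$ and $(u',u^*)$, pair with $\psi$, and integrate over $[0,\tau]$.

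By the equation for $\psi$ and the smoothness of $V$ and $W$, both $\psi$ and $\DD(W\Pi\bar\psi)$ obey the derivative bounds in \eqref{weak} with $A=\|\psi\|_\infty$. So the terms with $H-H'$, like the term with $f-f'$, contribute $\la EM^{-\kappa}$. Since $\beta$ vanishes at both endpoints,
\begin{equation}\label{pair}
\big|\re\langle(v_M-v'_M)(\tau),\xi-\xi'\rangle-\mathsf Q(g-g')\big|\la EM^{-\kappa},
\end{equation}
where, with $O=e^{-i\tau\Delta}\UU(\tau,0)$,
\[
\mathsf Q(g)=\re\big\langle(O-1)P_M\phi^\omega,-\Delta\tilde P_M\phi^\omega\big\rangle .
\]
By Proposition \ref{mor} and \eqref{basic}, Lemma \ref{HS} applies, and $\|O-1\|_{HS}^2\lesssim K$. Because $O$ is unitary, we also have $\sum_n|\re(O-1)_{nn}|=\frac12\|O-1\|_{HS}^2$. So the Hermitian matrix of $M^{5/2+2\kappa}\mathsf Q$ has norm $O(1)$, and its trace and squared Hilbert--Schmidt norm are $O(K)$. Lemma \ref{cond} gives
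\[
|\E_\BB\mathsf Q(g-g')|\la EM^{-2\kappa},\qquad\|\E_\BB\xi\|_2\la M^{-\frac14-\kappa}K^{\frac12}=E^{\frac12}M^{1-\kappa}.
\]
Finally, at time $\tau$,
\[
\E_\BB\langle v_M,\xi\rangle=\tfrac12\E_\BB\langle v_M-v_M',\xi-\xi'\rangle+\langle\E_\BB v_M,\E_\BB\xi\rangle,
\]
and $\|v_M(\tau)\|_2\lesssim E^{1/2}/M$. With \eqref{pair} this yields
\[
|\E_\BB\Gamma_M(\tau)|\lesssim EM^{C\ep-\kappa}.
\]
But $\Gamma_M(\tau)\le-EM^{-\kappa/2}$ everywhere on $\BB$. Choosing $\ep$ with $C\ep<\kappa/2$, and then $E_0$ large, we reach a contradiction. \qed

\section{Proof of Proposition \ref{nonlin}}\label{proofnonlin}

We expand $\NN$ by means of the quintilinear form
\[
u_1\bar u_2u_3\bar u_4u_5-\sum_{j=1,3,5}u_j\int\prod_{i\ne j}\tilde u_i,
\]
where $\tilde u_i$ is $u_i$ for odd $i$ and $\bar u_i$ for even $i$. We call the subtracted terms gauge terms. Each input is either \emph{deterministic} ($v$, $v'$ or $v-v'$) or \emph{random} ($z$, $z'$ or $z-z'$).

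Decompose the inputs dyadically and order the frequencies as $N_1\ge\dots\ge N_5$, breaking ties by a fixed rule. Let $f_1,\dots,f_5$ be the factors in this order, conjugates included, before localization.

By \eqref{str} and \eqref{z1}, every input satisfies
\[
N^{3/4}\|P_Nf\|_{L^4(I\times\T^3)}+N^{-1/12}\|P_Nf\|_{L^{12}(I\times\T^3)}\le c_N(f),
\]
where $\|c(f)\|_{\ell^2}$ is $\lesssim\|f\|_{X^1}$ for a deterministic input and $\lesssim|I|^{1/12}[f]$ for a random one. Put $\mathcal P=\prod_{j=2}^5P_{N_j}f_j$. H\"older's inequality and summation in $N_4,N_5$ give
\begin{equation}\label{four}
\begin{aligned}
\sum_{N_2\ge\dots\ge N_5}N_2^{\frac12}\|\mathcal P\|_{L^2}&\lesssim\sum_{N_2\ge N_3}\Big(\frac{N_3}{N_2}\Big)^{\frac14}c_{N_2}(f_2)c_{N_3}(f_3)\|f_4\|_Z\|f_5\|_Z\\
&\lesssim\|c(f_2)\|_{\ell^2}\|c(f_3)\|_{\ell^2}\|f_4\|_Z\|f_5\|_Z .
\end{aligned}
\end{equation}
Let $\|h\|_{Y^{-s}}\le1$. In the pairing with $h$ only $h'=h_{\le16N_1}$ matters, and $\|h'\|_{Y^0}\le N_1^sc'_{N_1}$ with $\|c'\|_{\ell^2}\lesssim1$. The product term is
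\[
\iint P_{\le8N_2}\big(P_{N_1}f_1\cdot\overline{h'}\big)\,\mathcal P .
\]

\noindent{\bf Case 1: $f_1$ is deterministic.} Cut $P_{N_1}f_1$ and $h'$ into cubes of side $\sim N_2$ and use \eqref{str} with $p=4$. The first factor then has $L^2$ norm $\lesssim N_2^{1/2}\|P_{N_1}f_1\|_{Y^0}\|h'\|_{Y^0}$, where $f_1$ is measured without its conjugate. Summing in $N_1$ gives the $X^s$ norm of this input times \eqref{four}.

\smallskip\noindent{\bf Case 2: $f_1$ is random.} If $f_1$ is not conjugated, we combine the product with the gauge term in which $f_1$ stands outside the integral. This removes the spatial mean of $P_{N_1}f_1\cdot\overline{h'}$. Whether or not $f_1$ is conjugated, \eqref{z1} and \eqref{z2} then bound the first factor in $L^2$ by a constant times
\[
[f_1]N_1^{s-\sigma}\min\big(|I|^{\frac12},(N_2/N_1)^{\frac12}\big)\le[f_1]\,|I|^\theta N_2^{\frac12}N_1^{s-\sigma-\frac12+\theta}.
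\]
For small $\theta$ this is summable in $N_1$, and we get $|I|^\theta[f_1]$ times \eqref{four}.

\smallskip\noindent{\bf Case 3: the remaining gauge terms.} We estimate these in $L^1(I;H^s)$, which gains a factor $|I|$. If the outer factor is deterministic, we place it in $L^\infty H^s$ and the others in $L^\infty L^4$, without any decomposition.

If the outer factor is random, it is not $f_1$, and its $H^s$ norm costs at most $N_1^{s-\sigma}\le N_1^{1/2}$. Inside the integral we place $P_{N_1}f_1$ in $L^\infty L^2$, which gains $N_1^{-3/4}$, and the other three factors in $L^\infty L^6$. The dyadic sum converges.

\smallskip
In every term only one input is measured in $X^s$. The terms of Case 3, and all terms with a random input, carry a positive power of $|I|$. This proves \eqref{na}. In Cases 1 and 2 at least one of $f_4,f_5$ is not a difference, and its $Z$ norm is $\lesssim\eta A$. This proves \eqref{nb} and \eqref{nc}. \qed

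\end{document}
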